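# Strong approximation of random domino tilings of arbitrary regions by the Gaussian Free Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study height fluctuations of random domino tilings in the liquid part of an arbitrary region, with no assumption on its boundary or topology. The centered height function is coupled with the Gaussian Free Field in the Kenyon–Okounkov coordinates. Up to an additive constant, the error has a bounded second moment at each point and is $O(\sqrt{\log N\log\log N})$ uniformly on compact sets. This order is optimal. Moreover, the fluctuations are tight, and every scaling limit is a Gaussian Free Field plus an independent harmonic function. Our main tools are a maximum principle for monomer correlations, the KP and Toda equations, and the stochastic heat flow.

## 1. Introduction

The fluctuations of a random tiling are expected to be described by the Gaussian Free Field (GFF) in a complex structure determined by the limit shape [KO]. For dominos, Kenyon [K2] proved this for special boundary conditions without frozen facets. Bufetov and Knizel [BK] proved it for rectangular Aztec diamonds, where one side of the domain is arbitrary. They test the height function against polynomials along rows, and suggest that a larger class of test functions should be allowed. Here the whole boundary is arbitrary, and the height function is compared with the GFF at individual faces of the lattice.

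**Regions.** We consider any sequence of planar bipartite dimer models which coincide with uniform domino tilings over an open set $\mathcal L$. We assume only that the rescaled height function has a $C^1$ limit shape with non-extremal slope on $\mathcal L$, see Definition 2.1. Outside $\mathcal L$ there may be frozen facets, any number of holes, and arbitrary edge weights.

**Strong approximation.** Let $\bar h$ be the centered height function and $1/N$ the mesh size. Theorem 6.1, our main result, gives a coupling with a GFF $\Phi_N$, smoothed at the lattice scale, such that
$$\mathbf E\big|\sqrt\pi\,\bar h(x)-\Phi_N(x)-c_N\big|^2\le C,\qquad \max_x\big|\sqrt\pi\,\bar h(x)-\Phi_N(x)-c_N\big|\le C\sqrt{\log N\log\log N}.$$
Here $x/N$ runs over a compact subset of $\mathcal L$ and $c_N$ is a random constant. The second bound holds with probability tending to one, and no coupling achieves a smaller order. This is an analogue for tilings of the Komlós–Major–Tusnády theorem [KMT].

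**Scaling limits.** Theorem 5.3 shows that smooth averages of $\nabla\bar h$ have bounded variance, and that every subsequential limit is a GFF plus an independent harmonic function. In this generality the harmonic part need not be Gaussian, see Section 7.

**Extreme values.** Belius and Wu [BW] asked for the leading order of the maximum of a dimer height function. Corollary 6.2 gives it on compact subsets of the liquid region of an arbitrary domain.

More is known about general domains for *lozenge* tilings. Aggarwal [A] proved universality of local statistics. Convergence to the GFF was obtained for certain curved limit shapes by Kenyon [K3], and recently for a large class of simply connected polygons by Huang [H]. Other approaches use discrete log-gases [BGG] and t-embeddings [CLR]. These are theorems on weak convergence. Pathwise couplings with the GFF are known for continuous fields such as the sine-Gordon field [BH].

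We use no exact formula for the domain. A switching argument of the type used in [JS], [JSV] shows that one monomer correlation dominates the whole inverse Kasteleyn matrix. Its logarithm obeys a comparison principle, and hence is close to a smooth function; this step is inspired by [Se], [Sa]. Approximate discrete exponentials and parametrices are used as in [K3], [H]. The coupling is the heat flow transport of [KM], whose velocity we bound by Stein's method [St]. Finally, the cumulants of the harmonic part satisfy the first KP and Toda equations [UT], and we show that these equations force the variance to be bounded. Related identities for height correlations are studied in [Ba].

Our results are interior ones. We do not control the constant $c_N$ or the field near the frozen boundary. In particular, we do not identify the Dirichlet boundary condition predicted in [KO].

The plan of the paper is the following. Section 2 fixes the model. Section 3 constructs a smooth gauge, and Section 4 analyzes the inverse Kasteleyn matrix in it. Sections 5 and 6 treat scaling limits and the coupling. Section 7 lists examples. Two computations are placed in the appendices.

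## 2. The model description

### 2.1. Tilings and the height function

White vertices form $\mathbb Z^2$, and black vertices form $\mathbb Z^2+(\frac12,\frac12)$. They are adjacent if $w-b\in\mathcal E=\{(\pm\frac12,\pm\frac12)\}$.

A *region* $D$ is a finite planar bipartite graph with positive edge weights which has a perfect matching. It *contains* an open set if it coincides there with the lattice above, with unit weights. A *tiling* is a perfect matching, chosen with probability proportional to its weight.

Orient the edges from black to white, and let $n_e$ be the indicator of the edge $e$. The height function $h$ is constant on faces and increases by $n_e-\frac14$ when $e$ is crossed from right to left. The function $\bar h=h-\mathbf Eh$ is defined globally, up to an additive constant. For a compactly supported 1-form $\alpha$ put $X(\alpha)=\sum_en_e\int_e\alpha$. By Stokes' formula,
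$$X(\alpha)-\mathbf EX(\alpha)=\int\bar h\,d\alpha. \tag{2.1}$$

**Definition 2.1.** A connected open set $\mathcal L$ is *liquid* for a sequence of regions $D_N$ if each of its points lies in a disc $O$ with the following properties.

- $D_N$ contains $NO$ for large $N$.
- Modulo constants, $N^{-1}h(N\,\cdot)$ converges in probability, uniformly on $O$, to a deterministic $C^1$ function $\mathfrak h$.
- The current $j=(\partial_2\mathfrak h,-\partial_1\mathfrak h)$ takes values in $(-\frac12,\frac12)^2$.

We fix such $D_N$ and $\mathcal L$. Constants $c,C$ may depend on the limit shape and on a compact subset of $\mathcal L$, and $N$ is always large. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable.

### 2.2. The Kasteleyn matrix

Let $K(b,w)=\varepsilon_{w-b}$, where $\varepsilon_e=-1$ for $e=(\frac12,\frac12)$ and $\varepsilon_e=1$ for the other $e\in\mathcal E$. If $D$ contains a ball, it has a Kasteleyn matrix equal to $K$ on this ball, which we also call $K$. By [K1], distinct edges $(b_i,w_i)$ are all present with probability
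$$\det\big[K(b_i,w_i)K^{-1}(w_i,b_l)\big]_{i,l}. \tag{2.2}$$
Let $G(w,b)$ be the ratio of the partition functions of $D\setminus\{w,b\}$ and $D$. Cramer's rule gives $|K^{-1}|\le G$.

Put $\mathcal P(\xi)=\sum_{e\in\mathcal E}\varepsilon_ee^{\xi\cdot e}$. Let $\mathcal R(B)$ be the average of $\log|\mathcal P(B+ik)|$ over $k\in[0,2\pi]^2$. We use the following facts from [KOS], [KO].

- $\mathcal R$ is convex. On an open set $\mathcal A$ it is smooth with positive Hessian, and $\nabla\mathcal R$ maps $\mathcal A$ diffeomorphically onto $(-\frac12,\frac12)^2$.
- For $B\in\mathcal A$ the function $\mathcal P(B+ik)$ has exactly two zeros $\pm k(B)$ modulo $2\pi$. Up to a constant, $k(B)$ is $\pi\nabla\mathcal R(B)$ rotated by a right angle. We choose the zero for which $\mathbf v(B)=\nabla\mathcal P(B+ik(B))$ satisfies $\operatorname{Im}(\bar{\mathbf v}_1\mathbf v_2)>0$.
- Locally uniformly in $B\in\mathcal A$,
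$$\mathsf C_B(x):=\int_{[0,2\pi]^2}\frac{e^{ik\cdot x}}{\mathcal P(B+ik)}\frac{dk}{4\pi^2}=2\operatorname{Re}\frac{e^{ik(B)\cdot x}}{2\pi i\,(\mathbf v_1x_2-\mathbf v_2x_1)}+O(|x|^{-2}). \tag{2.3}$$

The *Kenyon–Okounkov complex structure* on $\mathcal L$ is given by the Cauchy–Riemann operator $\mathbf v(B(x))\cdot\nabla$, where $\nabla\mathcal R(B(x))=j(x)$.

## 3. Construction of the gauge

Fix a point of $\mathcal L$ and let $B_0$ be the value of $B(x)$ there. Balls $\mathbb B_\rho$ are taken in the Euclidean structure whose Laplacian is $\sum\partial_i\partial_l\mathcal R(B_0)\,\partial_i\partial_l$. Lattice identities on a ball are meant to hold outside a boundary layer of bounded width.

### 3.1. Smooth gauges

A function $U$ on $\mathbb B_\rho$ is *$\varepsilon$-admissible* if
$$\operatorname{div}\nabla\mathcal R(\nabla U)=0 \tag{3.1}$$
and $\nabla U$, transported to the unit ball, is within $\varepsilon$ of $B_0$ in $C^{8,1/2}$. We say *admissible* when $\varepsilon$ is a sufficiently small constant.

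Let $q$ be a function on the unit circle with small $C^{10}$ norm $\eta$, and let $\hat q$ be its harmonic extension. By Schauder estimates and the implicit function theorem, there is an $(\varepsilon+C\eta)$-admissible $U'$ with
$$U'-U=\rho\,q(\cdot/\rho)\ \text{ on }\partial\mathbb B_\rho,\qquad |U'-U-\rho\,\hat q(\cdot/\rho)|\le C(\varepsilon+\eta)\eta\rho. \tag{3.2}$$

By (3.1), $k(\nabla U)=\nabla\theta$ for some function $\theta$. Put $\mathbf v=\mathbf v(\nabla U)$. Let $Z$ be a bi-Lipschitz solution of $\mathbf v\cdot\nabla Z=0$ with bounded rescaled derivatives. Define $A$ by $A^2\mathbf v=(\partial_2Z,-\partial_1Z)$, and set
$$\phi_+=e^{i\theta}A,\qquad\phi_+^*=e^{-i\theta}A,\qquad Z_+=Z.$$
The subscript $-$ denotes the complex conjugates. Finally, let $K_U(b,w)=K(b,w)e^{U(w)-U(b)}$.

**Lemma 3.1.** *On $\mathbb B_\rho$ there are real kernels $E,E'$ with $K_UE=I$ and $E'K_U=I$, both of the form*
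$$2\operatorname{Re}\frac{\phi_+(w)\phi^*_+(b)}{2\pi i\,(Z(w)-Z(b))}+O(|w-b|^{-4/3}). \tag{3.3}$$
*There are also complex functions $f,f^*$ with $Kf=0$, $f^*K=0$, $|f|\asymp e^U$ and $|f^*|\asymp e^{-U}$.*

The proof is in Appendix A.

### 3.2. Monomer correlations

**Lemma 3.2.** *If $b'w'$ is an edge of weight one, then $G(w,b')G(w',b)\le G(w,b)$.*

*Proof.* Superpose a matching missing $w,b'$, a matching missing $w',b$, and the edge $b'w'$. The result consists of a path from $w$ to $b$, double edges, and some number $n$ of even cycles. It splits in exactly $2^n$ ways into a perfect matching and a matching missing $w,b$. It arises from at most $2^n$ pairs, because after $b'w'$ is removed, each path is split in a way forced by its endpoints. Weights are preserved. ∎

A function $u$ on white vertices is extended to black ones by $u(b)=\max_{w\sim b}u(w)$. We call it a *potential* if
$$G(w,b)\le e^{u(w)-u(b)}.$$
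By Lemma 3.2, $\log G(\cdot,b_0)$ is a potential wherever it is finite. So is a maximum of such functions shifted by constants.

**Lemma 3.3.** *Let $u$ be a potential, $U$ admissible on $\mathbb B_\rho$, and $y=u-U$. Let $V\subset\mathbb B_\rho$ be a set of white vertices, and let $\partial V$ consist of the black vertices with neighbors both inside and outside $V$. Then for $w\in V$,*
$$\min_{\partial V}y-C\log\rho\le y(w)\le\max\{y(w'):w'\in V\text{ adjacent to }\partial V\}+C\log\rho.$$

*Proof.* We have $1_Vf=K^{-1}K(1_Vf)$, and $K(1_Vf)$ is supported on $\partial V$. Hence $e^{U(w)}\le C\sum_{b\in\partial V}e^{u(w)-u(b)+U(b)}$, which is the lower bound.

For the upper bound we may assume that $w$ is not adjacent to $\partial V$. Let $V'$ consist of the black vertices all of whose neighbors are in $V$. Argue in the same way with $1_{V'}f^*=(1_{V'}f^*)KK^{-1}$, evaluated at a neighbor of $w$. ∎

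**Lemma 3.4.** *There are $\beta,\varepsilon_1>0$ with the following property. If $|u-U|\le M$ on $\mathbb B_\rho$, then on the concentric ball $\mathbb B_s$*
$$\operatorname{osc}_{\mathbb B_s}(u-U)\le CM(s/\rho)^\beta+C\log s,$$
*provided that $s\ge3$ and the right-hand side is at most $\varepsilon_1s$.*

*Proof.* Suppose that $\operatorname{osc}_{\mathbb B_\rho}y\le\varepsilon_1\rho$. Put $m=\min_{\mathbb B_\rho}y$ and $a=\max_{\mathbb B_{\rho/200}}y-m$. We show that
$$y\ge m+ca-C\log\rho\quad\text{on }\mathbb B_{\rho/200}. \tag{3.4}$$
The lemma follows by iteration. Below, lengths are measured in units of $\rho$.

Call white vertices *linked* if they have a common neighbor. Take the linked component of the maximum point in $\{y>m+a-C\log\rho\}$, add the vertices linked to it, and apply the upper bound of Lemma 3.3. We find a linked path from $\mathbb B_{1/200}$ to distance $\frac12$ on which $y\ge m+a-C\log\rho$.

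Now suppose that a strip $\{|x_2|<\kappa/2\}$ is crossed by a linked path on which $y\ge m+a'$, where $0<a'\le a$. Let $V$ be the part of the strip between this path and a line $x_1=x_*$ to its right. The harmonic function
$$\hat q=c\big(e^{-\pi x_1/\kappa}\cos(\pi x_2/\kappa)-e^{-\pi x_*/\kappa}\big)$$
is at most $1$ in the unit ball. It is non-positive on the sides of the strip and at $x_1=x_*$. Every vertex of $\partial V$ is adjacent to the path or is within a lattice step of these three sides. Apply (3.2) to $a'\hat q/\rho$, and then the lower bound of Lemma 3.3 to $U'$. This gives
$$y\ge m+a'\hat q-C(\varepsilon+\varepsilon_1)a'-C\log\rho\quad\text{on }V.$$

We use this twice. Stop the path found above when it leaves $[-\frac1{10},\frac1{10}]^2$, say through the top side. It crosses the strip $\frac1{20}<x_2<\frac1{10}$. So the inequality in (3.4) holds on the disc of radius $\frac1{50}$ around $(\frac15,\frac3{40})$. This disc contains a crossing of the strip of width $\frac1{50}$ whose axis joins its center to the origin. A second application gives (3.4). ∎

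### 3.3. The gauge of the limit shape

Let $u=\log G(\cdot,b_0)$ in $D_N$, where $b_0/N$ tends to a point of $\mathcal L$.

**Proposition 3.5.** *Every point of $N\mathcal L$ is the center of a ball of radius $cN$ which carries an admissible $U_N$ with $|u-U_N|\le C\log N$. Moreover, $\nabla U_N(Nx)\to B(x)$ smoothly.*

*Proof. Step 1.* We first show that in a small macroscopic ball
$$G(w,b)\ge e^{-C|w-b|-o(N)}. \tag{3.5}$$
Let $r=\max(C|w-b|,\delta N)$, where $\delta>0$ is arbitrarily small. For a tiling $\omega$, viewed as an involution, put $S_0=\{w\}$ and let $S_{k+1}\supset S_k$ be the set of neighbors of $\omega(S_k)$. Define $T_k$ in the same way starting from $b$. The Brunn–Minkowski inequality gives $|S_k|,|T_k|\ge k^2$. Take $k_0\asymp r$ such that $S_{k_0}$ and $T_{k_0}$ lie in the ball $\mathbb B_r$ centered at $w$.

Suppose that $V_k=S_k\cup\omega(S_k)$ misses $T_{k_0}$ for all $k\le Lr$. By the isoperimetric inequality, at least $cr$ edges of $\mathbb B_r$ leave $V_k$ for each $k\in[k_0,Lr]$. At most $4|S_{k+1}\setminus S_k|$ edges leave $V_k$ from black vertices, and equally many leave it from white vertices. All these edges are vacant.

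Let $q_e>0$ be periodic edge probabilities with current $\nabla\mathcal R(B_0)$, and let $h_q$ be their height function. Given $\epsilon>0$, we can shrink the macroscopic ball so that $\operatorname{osc}_{\mathbb B_{2r}}(h-h_q)\le\epsilon r$ with probability at least $\frac12$. Let $\chi$ be a cutoff between $\mathbb B_r$ and $\mathbb B_{2r}$. Sum $\chi$ against the increments of $h-h_q$ along the dual loops bounding $V_k$, and sum by parts. We see that the sums of $\chi q_e$ over the edges leaving from white and from black vertices differ by at most $C\epsilon|S_{k+1}\setminus S_k|$. Summing over $k$ gives
$$cLr^2\le Cr^2+C\epsilon L^2r^2.$$
This is false if $L$ is large and then $\epsilon$ is small.

Hence, with probability at least $\frac12$, there is an alternating path of length at most $Cr$ from $w$ to $b$ which starts and ends with a domino. Switching it produces a matching of $D_N\setminus\{w,b\}$, and this map is at most $e^{Cr}$-to-one. This proves (3.5). By chaining, $u$ is finite over compact subsets of $\mathcal L$. Modulo constants, $N^{-1}u(N\,\cdot)$ has Lipschitz subsequential limits $U_0$ in the locally uniform topology.

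*Step 2.* Let $U_0$ be differentiable at $x$, with gradient $B$. Let $Q$ be an $n\times n$ block of black vertices near $Nx$, with $n=\lfloor\delta N\rfloor$. We let $N\to\infty$ and then $\delta\to0$. Write $K_B$ for the matrix in the linear gauge with gradient $B$. The entries of $K_B^{-1}$ near $Q$ are at most $e^{o(n)}$. For $t\in\mathbb R^2$, Kasteleyn's theorem gives
$$\mathbf E\exp\sum_{b\in Q}t\cdot(\omega(b)-b)=\det\big[K_{B+t}K_B^{-1}\big]_{Q\times Q}.$$

Let $K_B^\circ$ be the analogous matrix on the $n\times n$ torus with Bloch phases. Its eigenvalues are the values $\mathcal P(B+ik)$ on a shifted grid. The matrices differ only in $O(n)$ boundary rows. So the matrix in the determinant is $K^\circ_{B+t}(K_B^\circ)^{-1}$ plus a matrix of rank $O(n)$ and norm at most $e^{o(n)}\|(K_B^\circ)^{-1}\|$. The determinant is therefore at most
$$\Big|\frac{\det K^\circ_{B+t}}{\det K_B^\circ}\Big|\,\Big(e^{o(n)}\|(K_B^\circ)^{-1}\|\,\|(K^\circ_{B+t})^{-1}\|\Big)^{Cn}.$$
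Take logarithms and average over the phases. Since $|\mathcal P|^{-1/4}$ is integrable on each torus, the two norms contribute $O(n\log n)$. Jensen's inequality now yields
$$t\cdot j(x)\le\mathcal R(B+t)-\mathcal R(B)\quad\text{for all }t.$$
Thus $B=B(x)$. So $U_0$ is a $C^1$ weak solution of (3.1). It is therefore smooth, and admissible on small balls.

*Step 3.* Suppose that $|u-U|\le\epsilon\rho$ on $\mathbb B_\rho$, where $U$ is admissible and $\epsilon\rho\ge\log\rho$. Put $\delta=\epsilon^{1/20}$ and $\rho'=(1-\sqrt\delta)\rho$. Mollify $u-U$ at the scale $\delta\rho$, and use the result as boundary data in (3.2) on $\mathbb B_{\rho'}$. Then $\eta\le C\sqrt\epsilon$. By Lemma 3.4,
$$|u-U'|\le C\epsilon^{1+\beta/40}\rho+C\log\rho$$
near $\partial\mathbb B_{\rho'}$, and by Lemma 3.3 the same bound holds inside.

Start from $U=NU_0(\cdot/N)$ and $\epsilon=o(1)$, and iterate until the error is $C\log N$. The values of $\epsilon$ decrease at least geometrically. So the total change of the rescaled gauge and the relative loss of radius are both $o(1)$. Interior estimates give convergence of all derivatives. ∎

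Combining the proposition with Lemma 3.4, we obtain on a smaller ball
$$G(w,b)\le(2+|w-b|)^Ce^{U_N(w)-U_N(b)}. \tag{3.6}$$

## 4. Properties of the inverse Kasteleyn matrix

Let $D$ contain a ball on which $U$ is admissible, and write $\mathsf C(w,b)=e^{U(b)-U(w)}K^{-1}(w,b)$.

### 4.1. Regularity

Let $m(s)$ be the maximum of $|\mathsf C(w,b)|$ over $w,b\in\mathbb B_s$ with $|w-b|\ge s/4$.

**Lemma 4.1.** *For $w,b\in\mathbb B_{s/3}$,*
$$\mathsf C(w,b)=E'(w,b)+\sum_{\sigma,\tau=\pm}\phi_\sigma(w)\phi^*_\tau(b)R_{\sigma\tau}(w,b)+O(m(s)s^{-1/3}).$$
*The function $R_{\sigma\tau}(x,y)$ is holomorphic in $Z_\sigma(x)$ and $Z_\tau(y)$, is bounded by $Cm(s)$, and is the conjugate of $R_{-\sigma,-\tau}(x,y)$.*

*Proof.* Let $\chi$ be a cutoff between $\mathbb B_{0.8s}$ and $\mathbb B_{0.9s}$. Applying $E'$ to $K_U\chi\mathsf C$ gives $\mathsf C=E'+E'[K_U,\chi]\mathsf C$ on $\mathbb B_{s/2}$. The commutator has $O(s^2)$ entries of size $O(1/s)$. For $w'$ in its support, $f^*=\mathsf C(w',\cdot)$ solves $f^*K_U=0$ on $\mathbb B_{s/2}$ and is bounded by $m(s)$. With a cutoff $\chi'$ between $\mathbb B_{0.4s}$ and $\mathbb B_{0.45s}$, write $\chi'f^*=(\chi'f^*)K_UE$. Now substitute (3.3) for both $E'$ and $E$. ∎

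We call $D$ *regular* on a ball if $|\mathsf C(w,b)|\le C_0/|w-b|$ there, where $C_0$ is a fixed large constant.

**Proposition 4.2.** *For each $\gamma>0$ there is $\gamma'>0$ such that the following holds for large $\rho$. If $G(w,b)\le\exp(\rho^{\gamma'}+U(w)-U(b))$ on $\mathbb B_\rho$, then $D$ is regular on $\mathbb B_{\rho^{1-\gamma}}$.*

*Proof.* The potential $\max_{b\in\mathbb B_\rho}(\log G(\cdot,b)+U(b))$ lies between $U-C$ and $U+\rho^{\gamma'}$. The lower bound holds because some edge at each vertex has probability at least $\frac14$. With $\gamma'=\beta\gamma/4$, Lemma 3.4 gives $|\mathsf C|\le\rho^C$ on $\mathbb B_{\rho^{1-\gamma/4}}$. By Lemma 4.1, it suffices to find $s\in[\rho^{1-\gamma/2},\rho^{1-\gamma/4}]$ with $s\,m(s)\le\rho^{\gamma/4}$.

Suppose that this fails along a sequence with $\rho\to\infty$. Then $\rho^{-1}\le m\le\rho^C$ on this range, so for some $s$ in it $m(s)\le C(\gamma)\,m(s/8)$. Rescale space by $s$. Along a subsequence, $R_{\sigma\tau}/m(s)$ converge to kernels $R^\infty_{\sigma\tau}$, which are not all zero.

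Take a real form $\alpha$ supported in $\mathbb B_{1/4}$, and let $\alpha_s$ be its pullback to $\mathbb B_{s/4}$. Consider $Y=X(\alpha_s)/(s\,m(s))=\sum_ea_en_e$, where $a_e=O(1/(s^2m(s)))$. By (2.2), the cumulants of $Y$ are combinations of traces $\operatorname{tr}(a^{j_1}\Pi\cdots a^{j_l}\Pi)$, with $\Pi(e,e')=K_U(e)\mathsf C(w_e,b_{e'})$. The Hilbert–Schmidt norm of $a\Pi$ is bounded, and the contribution of $E'$ to it is $O(\sqrt{\log s}/(s\,m(s)))\to0$. In cumulants of order at least two, the terms with some $j_i\ge2$ tend to zero.

Factors $\phi_\sigma\phi_\tau^*$ with $\sigma\ne\tau$ oscillate, since $2k\notin2\pi\mathbb Z^2$, and so they disappear in the limit. For the others, summing over the four edges at $b$ gives, to leading order,
$$\sum_{e\in\mathcal E}(\alpha\cdot e)\,K_U(b,b+e)\,\phi_+(b+e)\phi_+^*(b)=A^2\,\alpha\cdot\mathbf v=\frac{\alpha\wedge dZ}{dx_1\wedge dx_2}. \tag{4.1}$$
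So the moments of $Y-\mathbf EY$ converge to those of a variable with Laplace transform $e^{-t\operatorname{tr}T}\det(1+tT)$. Here $T$ is the trace class operator with the smooth kernel $(\alpha\wedge dZ_\sigma)R^\infty_{\sigma\tau}$. Such a determinant is $O(e^{\epsilon|t|})$ for each $\epsilon>0$. Hence the limiting variable is constant, and $\operatorname{tr}T^2=0$ for every $\alpha$.

Polarization gives $R^\infty_{\sigma\tau}(x,y)R^\infty_{\tau\sigma}(y,x)\equiv0$ for all $\sigma,\tau$. By analyticity and the conjugation symmetry, all four kernels vanish. This is a contradiction. ∎

By (3.6), for every fixed $\gamma>0$ the region $D_N$ is regular on all balls of radius $N^{1-\gamma}$ over a compact subset of $\mathcal L$.

We also need a conditional version. Condition on all dominos not contained in a ball $\mathbb B_\rho$. The rest of the tiling is a uniform tiling of a random region $D'$, and $\mathbf E\,G_{D'}(w,b)\le G_{D_N}(w,b)$. By (3.6), Markov's inequality and Proposition 4.2,
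$$\mathbf P\big(D'\text{ is not regular on }\mathbb B_{\rho^{1-\gamma}}\big)\le Ce^{-\rho^{c}},\qquad c=c(\gamma)>0. \tag{4.2}$$

### 4.2. Smooth statistics

For a region regular on $\mathbb B_s$ put
$$F_{\sigma\tau}(x,y)=R_{\sigma\tau}(x,y)+\frac{\sigma\,\delta_{\sigma\tau}}{2\pi i\,(Z_\sigma(x)-Z_\sigma(y))}.$$
Let $\|\alpha\|=\max_{k\le3}s^{k+1}\sup|\nabla^k\alpha|$, and let $*$ be the Hodge star of the coordinate $Z$.

**Lemma 4.3.** *Let $D,D'$ be regular on $\mathbb B_s$. Let all forms below have norm at most one, and let them and $\psi$ be supported in $\mathbb B_{s/4}$.*

(a) *$\mathbf E_DX(\alpha)-\mathbf E_{D'}X(\alpha)$ and $\operatorname{Var}_DX(\alpha)$ are $O(1)$.*

(b) *If $\alpha=*d\psi$, then*
$$\mathbf E_DX(\alpha)-\mathbf E_{D'}X(\alpha)=O(s^{-1/4}),\qquad\operatorname{Cov}_D(X(\alpha),X(\alpha'))=\frac1\pi\int d\psi\wedge\alpha'+O(s^{-1/4}).$$

(c) *If $k\ge2$ and the supports of $\alpha_1,\dots,\alpha_k$ are at mutual distance at least $cs$, then the joint cumulant of the $X(\alpha_i)$ equals*
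$$(-1)^{k-1}\sum_{k\text{-cycles }\pi}\ \sum_{\sigma_1,\dots,\sigma_k}\int\prod_i(\alpha_i\wedge dZ_{\sigma_i})(x_i)\,F_{\sigma_i\sigma_{\pi(i)}}(x_i,x_{\pi(i)})+O(s^{-1/4}).$$

*Proof.* Substitute Lemma 4.1 into (2.2). Remove the oscillating terms by summation by parts, and use (4.1). This proves (c). It also shows that the difference of the means is
$$2\operatorname{Re}\int(\alpha\wedge dZ)\,(R_{++}^D-R^{D'}_{++})(x,x)+O(s^{-1/3}).$$
The integral is $O(1)$. It vanishes for $\alpha=*d\psi$, because $*d\psi\wedge dZ=-2\bar\partial\psi\,d^2Z$.

For the covariance, fix an edge $e$ at $x$. Let $L_x$ be the affine function of $Z,\bar Z$ with $L_x(x)=0$ and $dL_x=\alpha'(x)$. Let $\chi$ be a cutoff between $\mathbb B_{s/4}$ and $\mathbb B_{s/3}$. By (2.1), we may replace $\alpha'$ in $\operatorname{Cov}(n_e,X(\alpha'))$ by $\alpha'_x=\alpha'-d(\chi L_x)$. This form is $O(|y-x|/s^2)$ at $y$, while edge covariances are $O(|y-x|^{-2})$. Summing absolute values proves (a).

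The error terms in (3.3) and Lemma 4.1 contribute $O(s^{-1/3})$ to the covariance. Riemann sum errors and oscillating terms contribute $O(s^{-1}\log s)$. What remains is
$$-\sum_{\sigma,\tau}\iint(\alpha\wedge dZ_\sigma)(x)\,(\alpha'_x\wedge dZ_\tau)(y)\,F_{\sigma\tau}(x,y)F_{\tau\sigma}(y,x).$$
The product of kernels is $\delta_{\sigma\tau}/(4\pi^2(Z_\sigma(x)-Z_\sigma(y))^2)$ plus a function holomorphic in $Z_\sigma(x),Z_\tau(y)$. The latter annihilates exact forms in $y$ and $*d\psi$ in $x$, so it contributes nothing.

Write $\alpha'=p\,dZ+q\,d\bar Z$. Let $\mathcal B$ be the Beurling transform, with kernel $-1/(\pi Z^2)$, so that $\mathcal B\bar\partial=\partial$. The singular part equals
$$-\frac{2}{4\pi^2}\operatorname{Re}\Big(4\pi i\int\bar\partial\psi\,(\mathcal Bq-p)\,d^2Z\Big)=\frac1\pi\int d\psi\wedge\alpha'.\qquad∎$$

### 4.3. Height increments

**Lemma 4.4.** *In $D_N$, let $x/N,y/N$ lie in a compact subset of $\mathcal L$, and let $d=2+|x-y|$ and $p\ge2$.*

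(a) *If $d\le N^{1-\gamma}$, then $\|\bar h(x)-\bar h(y)\|_p\le C(p+\log d)$.*

(b) *If $d\le N^{1/20}$ and $p\le\log N$, then $\|\bar h(x)-\bar h(y)\|_p\le C\sqrt{p\log d}$.*

*Proof.* It suffices to treat horizontal and vertical segments.

(a) Let the segment be a side $I$ of a dual square loop enclosing a vertex set $V$. For edges crossing the loop put
$$s_e=1_V(w_e)-1_V(b_e),\qquad\Pi(e,e')=s_eK_U(e)\mathsf C(w_e,b_{e'})+\delta_{ee'}1_V(b_e).$$
By (2.2), $\Pi$ is a correlation kernel for the variables $1_V(b_e)+s_en_e\in\{0,1\}$. Their sum over $I$ is the height increment, up to a sign and a constant.

The identity $\mathsf C[K_U,1_V]\mathsf C=1_V\mathsf C-\mathsf C1_V$ gives $\Pi^2=\Pi$. Hence $\Pi_{II}-\Pi_{II}^2=\Pi_{II^c}\Pi_{I^cI}$. By regularity, both factors have Hilbert–Schmidt norm $O(\sqrt{\log d})$. So the eigenvalues $\mu$ of $\Pi_{II}$ satisfy $\sum|\mu(1-\mu)|\le C\log d$. For every complex $\mu$,
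$$\big|(1+(e^{\pm1}-1)\mu)e^{\mp\mu}\big|\le e^{C|\mu(1-\mu)|}.$$
Therefore $\mathbf Ee^{\pm(\bar h(x)-\bar h(y))}\le d^C$, which implies (a).

(b) On a ball of radius $N^{1/3}$ the gauge $U_N$ differs from a linear one by $O(1)$. In the linear gauge, Lemma 4.1 applies with $E=E'=\mathsf C_B$ and gives $\mathsf C=\mathsf C_B+O(N^{-1/3})$.

A horizontal increment counts the black vertices of a row which are matched upwards. Split $\mathcal P=\mathcal P_{\rm up}+\mathcal P_{\rm down}$ accordingly. For $\mathsf C_B$, the kernel of this process is the Fourier multiplier by the indicator of the arc $\{k_1:|\mathcal P_{\rm up}|>|\mathcal P_{\rm down}|\}$. This is a discrete sine kernel $S$.

By [KRD, Theorem 1], the restriction of $S$ to $d$ consecutive sites has at most $C\log d\,\log(2/\epsilon)$ eigenvalues in $(\epsilon,1-\epsilon)$. An eigenvalue $\mu$ contributes at most $\min\big(|\lambda|,C\lambda^2e^{|\lambda|}\mu(1-\mu)\big)$ to the centered logarithmic Laplace transform at $\lambda$. Splitting the eigenvalues at $\epsilon=e^{-2|\lambda|}$ when $|\lambda|>1$, we see that the total is at most $C\lambda^2\log d$.

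Since $1+(e^\lambda-1)S\ge e^{-|\lambda|}$, the error in the kernel adds at most $Ce^{2|\lambda|}d^2N^{-1/3}$. Now take $\lambda=\pm\sqrt{p/\log d}$. Vertical increments are treated in the same way. ∎

## 5. Scaling limits

### 5.1. The complex structure

Each ball of Proposition 3.5 carries the complex structure of $U_N$. On overlaps the functions $U_N$ differ by $O(\log N)$. By interpolation, their rescaled Beltrami coefficients differ by $O(N^{-1/2})$ in every $C^k$.

An *adapted chart* is a sequence of diffeomorphisms $\zeta_N$ from an open subset of $\mathcal L$ into $\mathbb C$ with two properties. It converges smoothly to a diffeomorphism, and its Beltrami coefficients agree with those of the $U_N$ to the accuracy above. The limit is conformal in the Kenyon–Okounkov structure.

Every relatively compact open subset of $\mathcal L$ has an adapted chart. To see this, glue the coefficients by a partition of unity, cut them off, and take the normalized solution of the Beltrami equation in the plane. By Lemma 4.3(a), Lemma 4.3(b) remains valid for the star of an adapted chart.

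From now on we use the coordinate $Z=N\zeta_N(x/N)$ of a connected adapted chart. Put $g=\sqrt\pi\,\bar h$ and $g(f)=\int gf\,d^2Z$.

### 5.2. The heat flow

Fix a compact set $\mathcal K_1$ in the image of the chart. Let $\vartheta$ be a macroscopic cutoff equal to one near $N\mathcal K_1$. Let $\varrho$ be a smooth macroscopic probability density supported away from $N\mathcal K_1$. We view
$$Y_0=\vartheta\cdot(g-g(\varrho))$$
as a function modulo constants on a flat torus of side $CN$.

Let $P_t=e^{t\Delta}$, with kernel $p_t$. Let $\Xi_t$ be an independent centered Gaussian field with covariance $Q_t=(1-P_{2t})(-\Delta)^{-1}$. Define
$$Y_t=P_tY_0+\Xi_t,\qquad W(\psi)=\Xi_t(Q_t^{-1}P_t\psi),\qquad S_t(\psi)=\mathbf E\big[Y_0(\Delta\psi)+W(\psi)\,\big|\,Y_t\big].$$
If $Y_0$ were a GFF, $S_t$ would vanish. Denote the variance of $W(\psi)$ by $\|\psi\|_*^2$. Its symbol is $|k|^2/(e^{2t|k|^2}-1)$, so
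$$\|\psi\|_*\le t^{-1/2}\|P_{t/2}\psi\|_{L^2}. \tag{5.1}$$

**Proposition 5.1.** *There is $a\in(0,1)$ with the following property. Let $1\le r=\sqrt t\le N$. Let $\psi$ be supported in the intersection of $N\mathcal K_1$ with a ball of radius $r$, and let $|\nabla^k\psi|\le r^{-k}$ for $k\le4$. Then*
$$\|S_t(\psi)\|_p\le Cr^{-a}\qquad\text{for }2\le p\le2r^a.$$

*Proof.* Since $h$ has bounded increments, $\|S_t(\psi)\|_p\le C(r+\sqrt p)$ for all $p$. So we may assume that $r$ is large. Fix a small $\gamma>0$ and put
$$\ell=r^{15/16},\qquad\ell_1=\ell^{1+\gamma},\qquad\ell_2=\ell^{1+2\gamma}.$$
We write $\prec$ for an inequality up to a factor $r^{C\gamma}$. An event is *typical* if it fails with probability at most $e^{-r^c}$. The exponent $a$ will be much smaller than $\gamma$ and $c$.

By a partition of unity, write $\psi=\sum_i\psi_i$ with $O((r/\ell)^2)$ terms, where $\psi_i$ is supported in $\mathbb B(x_i,\ell)$. Let $\mathcal F_i$ be generated by the dominos not contained in $\mathbb B(x_i,\ell_1)$. Let $\chi_i$ be a cutoff between the radii $2\ell_1$ and $3\ell_1$. Let $\varrho_i$ be a smooth probability density supported between the radii $3\ell_1$ and $4\ell_1$. Set
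$$X_i=g(\Delta\psi_i),\qquad\bar X_i=\mathbf E[X_i|\mathcal F_i],\qquad\delta_i=\chi_i\cdot(g-g(\varrho_i)).$$
Then $Y_0-\delta_i$ is $\mathcal F_i$-measurable. By Lemma 4.4(a), (4.2) and Lemma 4.3(b), on a typical event $\Omega$ we have, for all $i$,
$$|X_i|\prec1,\qquad\sup|\delta_i|\prec1,\qquad\|\delta_i\|_*\prec(\ell/r)^2,\qquad|\bar X_i|\prec\ell^{-1/4}. \tag{5.2}$$

Put $\mathcal M_i=\exp(-W(\delta_i)-\frac12\|\delta_i\|_*^2)$. By the Cameron–Martin formula, this weight replaces $Y_0$ by $Y_0-\delta_i$ in the definition of $Y_t$. Hence $\mathbf E[(X_i-\bar X_i)\mathcal M_i\,|\,Y_t]=0$. Subtracting these identities, we get $S_t(\psi)=\mathbf E[\Theta|Y_t]$, where
$$\Theta=W\Big(\psi+\sum_iX_i\delta_i\Big)-\sum_iX_i\big(\mathcal M_i-1+W(\delta_i)\big)+\sum_i\bar X_i\mathcal M_i.$$
On $\Omega$, the last two sums have $L^p$ norms $\prec p(\ell/r)^2$ and $\prec(r/\ell)^2\ell^{-1/4}=r^{-7/64}$.

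For the first term put $T_i=\int\psi_i+X_i\int\delta_i$. Replace each $\psi_i+X_i\delta_i$ by a point mass at $x_i$. By (5.1) and (5.2), on $\Omega$,
$$\Big\|\psi+\sum_iX_i\delta_i\Big\|_*\prec\frac1r\Big\|\sum_iT_i\,p_{t/2}(x_i,\cdot)\Big\|_{L^2}+\frac\ell r. \tag{5.3}$$

We have $\int\delta_i=g(f_i)$, where $f_i=\chi_i-\varrho_i\int\chi_i$ has mean zero and equals one on the support of $\psi_i$. Condition on the dominos not contained in $\mathbb B(x_i,\ell_2)$. By (4.2) and Lemma 4.3(b), the conditional covariance of $X_i$ and $g(f_i)$ is typically $-\int\psi_i$, up to an error $\prec\ell^{7/4}$. By parts (a) and (b) of that lemma, the product of their conditional means is also $\prec\ell^{7/4}$. So typically $|T_i|\prec\ell^2$, and the conditional mean of $T_i$ is $\prec\ell^{7/4}$.

Divide the indices into $\prec1$ classes, in each of which the balls $\mathbb B(x_i,\ell_2)$ are disjoint. Within a class the $T_i$ are conditionally independent. The Marcinkiewicz–Zygmund inequality in Hilbert space shows that the right-hand side of (5.3) has $L^p$ norm $\prec\sqrt p\,\ell/r+\ell^{-1/4}$. Thus $\|\Theta1_\Omega\|_p\le r^{-a}$ if $\gamma$ and $a$ are small.

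Finally, $\mathbf E[\Theta1_{\Omega^c}|Y_t]$ has $L^1$ norm at most $r^Ce^{-r^c}$, because each $\mathcal M_i$ has mean one given the tiling. Its $L^{2p}$ norm is at most $r^C$, since it equals $S_t(\psi)-\mathbf E[\Theta1_\Omega|Y_t]$. By interpolation, its $L^p$ norm is negligible. ∎

In the rest of this section we use the macroscopic coordinate $z=Z/N$, and $g(f)=\int gf\,d^2z$.

**Corollary 5.2.** *Let $\psi,f_1,\dots,f_k$ be supported in $\mathcal K_1$, with $C^4$ norms at most $N^\gamma$, and let $\int f_i=0$. Let $\Gamma$ be a fixed polynomial in the $g(f_i)$, or $\Gamma=e^{ig(f_1)}$. Then*
$$\mathbf E\Big[g(\Delta\psi)\Gamma+\sum_i\Big(\int\psi f_i\Big)\partial_i\Gamma\Big]=O(N^{C\gamma-a/4}).$$

*Proof.* Take $r=N^{1-a/4}$. Splitting $\psi$ into $O((N/r)^2)$ pieces gives $\|S_t(\psi)\|_2\le CN^{\gamma-a/4}$. Gaussian integration by parts gives
$$\mathbf E[S_t(\psi)\Gamma(Y_t)]=\mathbf E\Big[g(\Delta\psi)\Gamma(Y_t)+\sum_i\Big(\int f_iP_t\psi\Big)\partial_i\Gamma(Y_t)\Big].$$
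By Lemma 4.4(a) and chaining, the values of $Y_0$ are $O(N^{2\gamma})$ in each $L^p$. So $Y_t(f_i)-g(f_i)=O(N^{C\gamma}r/N)$ in each $L^p$. The same bound holds for $P_t\psi-\psi$. ∎

### 5.3. The harmonic part

**Theorem 5.3.** *Let $\mathcal L$ be liquid, and fix a connected adapted chart.*

(i) *For $f$ of mean zero supported in a fixed compact set, $\operatorname{Var}g(f)\le C\|f\|^2_{C^6}$. In particular, $g$ is tight as a distribution modulo constants.*

(ii) *On each relatively compact subdomain, every subsequential limit of $g$ is the sum of a GFF with zero boundary conditions and an independent harmonic function.*

*Proof.* For (i), a partition of unity reduces the claim to a small disc $\mathbb D$, where we use the exact coordinate of $U_N$. Fix a small $\gamma>0$.

Define the *reduced cumulants* of the variables $\bar h(f)$, $\int f=0$, as the usual ones, except that $-\frac1{2\pi^2}\iint f(z)f'(z')\log|z-z'|$ is subtracted from the covariance. A test function in $\mathbb D$ which annihilates harmonic functions is the Laplacian of a compactly supported function. So Corollary 5.2 has the following consequence.

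(†) *For test functions of norm $N^{C\gamma}$, the reduced cumulants of orders $2,3,4$ depend, up to $O(N^{-c})$, only on how the test functions act on harmonic functions.*

Let $\chi_d$ be a radial mollifier of radius $d$, and put
$$J_d(z)=2\pi i\,\partial(\bar h*\chi_d)(z),\qquad d(z)=\tfrac1{10}\operatorname{dist}(z,\partial\mathbb D),\qquad\lambda=\sup_{z\in\mathbb D}d(z)\|J_{d(z)}(z)\|_2.$$
We claim that $\lambda$ is bounded. Suppose that $\lambda\to\infty$. By Lemma 4.3(a), the points with $d(z)\le N^{-\gamma}$ contribute $O(1)$, so the supremum is attained elsewhere. Translate and rescale so that it is attained at $0$ and $d(0)=1$. Put $J=J_1(0)$, so that $\mathbf E|J|^2=\lambda^2$.

Apply Lemma 4.3(c) on a lattice ball of radius $N^{1-2\gamma}$ around this point. It shows that the cumulants of $k$ copies of $J_\epsilon$ and $l$ copies of $\bar J_\epsilon$, with separated supports in this ball, are given up to $O(N^{-c})$ by the functions $\kappa_{kl}$ of Appendix B for the kernel $2\pi i\sigma F_{\sigma\tau}$.

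The values and derivatives of $V,c,\kappa_{21},\kappa_{22},\kappa_{40}$ at the origin are Cauchy integrals over small disjoint circles. By (†), they agree up to $O(N^{-c})$ with the reduced cumulants of $J$, $\bar J$ and their derivatives. By (†) again, the derivatives of $J$ may be replaced by Cauchy integrals of $J_{d(z)}(z)$ over $|z|=1$, which have norm $O(\lambda)$. So the derivatives of $V$ and $c$ are $O(\lambda^2)$. Also $V=\lambda^2+O(1)$ and $c=\mu+O(1)$, where $\mu=\mathbf EJ^2$.

Decompose $J^2=\mu+\nu J+\mathsf e$ orthogonally in $L^2$. Then $\mathbf EJ^2\bar J=\nu\lambda^2$, and
$$\mathbf E|J|^4=|\mu|^2+|\nu|^2\lambda^2+\|\mathsf e\|_2^2.$$
The Toda equation (B.1) becomes $\lambda^2\|\mathsf e\|_2^2=O(\mathbf E|J|^4)$. Hence
$$\|\mathsf e\|_2=O(\Lambda),\qquad\Lambda=\lambda+|\nu|.$$

Let $z_1,z_2$ be the roots of $z^2-\nu z-\mu$, so that $\mathsf e=(J-z_1)(J-z_2)$ and $(z_1-z_2)^2=\nu^2+4\mu$. The distance from $J$ to $\{z_1,z_2\}$ is at most $|\mathsf e|^{1/2}$, and at most $2|\mathsf e|/|z_1-z_2|$. Use the first bound if $|\nu|\le3\lambda$ and the second one otherwise. In both cases $J$ is within $o(\lambda)$ in $L^2$ of a variable with values in $\{z_1,z_2\}$. Consequently
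$$|\mu|=(1+o(1))\lambda^2,\qquad|z_1-z_2|\ge\lambda,\qquad\Lambda\le C|z_1-z_2|.$$

The KP equation (B.2) says that $\mathbf EJ^4+3\mu^2=O(\lambda^2)$. On the other hand,
$$\mathbf EJ^4+3\mu^2=\mathbf E(\mu+\nu J+\mathsf e)^2+3\mu^2=\mu(z_1-z_2)^2+O(\lambda\Lambda^2).$$
So $\lambda^2\Lambda^2=O(\lambda\Lambda^2)$, a contradiction. The claim follows.

For a general $f$ and a small fixed $d$, write $f=f*\chi_d+\Delta\psi$ with $\psi$ compactly supported. The variance of $g(\Delta\psi)$ is bounded by Corollary 5.2. The variance of $g(f*\chi_d)$ is controlled by $\sup_z\|J_d(z)\|_2$, which is bounded by the claim and (†). This proves (i).

By (i), we may pass to the limit in Corollary 5.2. The characteristic functional $\varphi$ of a limit then satisfies a linear differential equation in each direction $\Delta\psi$, whose solution is
$$\varphi(f-\Delta\psi)=\varphi(f)\exp\Big(-\int\psi f-\tfrac12\int|\nabla\psi|^2\Big).$$
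So the variables $g(-\Delta\psi)$, with $\psi$ supported in the subdomain, define a GFF with zero boundary conditions. The same identity shows that the remainder is independent of it. The remainder vanishes on all $\Delta\psi$, so it is harmonic. ∎

## 6. Strong approximation

### 6.1. Statement of the theorem

Let $\mathcal K\subset\mathcal L$ be compact. Let $\zeta_N$ be an adapted chart mapping a connected neighborhood of $\mathcal K$ into $\{|z|<\frac12\}$. Let $\Phi$ be the GFF on the unit disc with zero boundary conditions, normalized so that its covariance has the singularity $-\frac1{2\pi}\log|z-z'|$. Put
$$\Phi_N(x)=\big(e^{N^{-2}\Delta}\Phi\big)\big(\zeta_N(x/N)\big).$$

**Theorem 6.1** (Strong approximation). *Let $\mathcal L$ be liquid for $D_N$. The tiling of $D_N$ can be coupled with $\Phi$ so that, at all centers of faces $x\in N\mathcal K$,*
$$\sqrt\pi\,\bar h(x)=\Phi_N(x)+c_N+H_N(x/N)+\xi_N(x).$$
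*Here $c_N$ is a random constant, $\mathbf E\|H_N\|^2_{C^k}\le C_k$ for all $k$, and*
$$\|\xi_N(x)\|_p\le C\sqrt{p\log p}\qquad\text{for }2\le p\le\log N.$$
*In particular, $\|\sqrt\pi\,\bar h(x)-\Phi_N(x)-c_N\|_2\le C$, and with probability tending to one*
$$\max_{x\in N\mathcal K}\big|\sqrt\pi\,\bar h(x)-\Phi_N(x)-c_N\big|\le C\sqrt{\log N\log\log N}. \tag{6.1}$$
*If $\mathcal K$ has non-empty interior, then for every coupling and every $c_N$ the left-hand side of (6.1) is at least $c\sqrt{\log N\log\log N}$ with probability tending to one.*

### 6.2. Proof of Theorem 6.1

Use the construction of Section 5.2, with $\mathcal K_1$ containing a neighborhood of the image of $\mathcal K$. Take the torus large enough to contain the disc of radius $N$.

*The coupling.* Define a vector field by $\mathcal V_t(Y_t)(x)=S_t(p_t(x,\cdot))$. Since $\dot Q_t=2P_{2t}$, Gaussian integration by parts gives
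$$\frac d{dt}\mathbf E\,\Gamma(Y_t)=\mathbf E\,D\Gamma(Y_t)[\mathcal V_t(Y_t)]$$
for smooth test functions $\Gamma$.

The field $Y_0$ takes finitely many values. Their conditional probabilities given $Y_t$ are normalized exponentials of continuous affine functionals. So $\mathcal V_t$ is a smooth Lipschitz vector field on $H^{-1}$, locally uniformly in $t\ge1$. Its flow therefore transports the law of $Y_1$ to the law of $Y_t$. Let $\mathcal Y_t$ be the trajectory with $\mathcal Y_1=Y_1$. From now on $S_t$ is evaluated at $\mathcal Y_t$, which does not change its law.

The estimates below show that $\mathcal Y_t$ converges as $t\to\infty$. Its limit $\mathcal Y_\infty$ is a GFF on the torus. Modulo constants,
$$P_1\mathcal Y_\infty(x)=P_2Y_0(x)+P_1\Xi_1(x)+\int_1^\infty S_t(p_{t+1}(x,\cdot))\,dt. \tag{6.2}$$
We have $|P_2Y_0-Y_0|\le C$ and $\|P_1\Xi_1(x)\|_p\le C\sqrt p$, and we include both terms in $\xi_N$. By the Markov property, $\mathcal Y_\infty$ is the sum of a zero boundary GFF on the disc and a field harmonic in the disc. The first summand is $\Phi$, and the second is included in $H_N$.

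It remains to split the integral. Let $\vartheta_1$ be a macroscopic cutoff supported in $N\mathcal K_1$ and equal to one near the image of $N\mathcal K$. For $t\le N^2$ write $p_{t+1}(x,\cdot)=\psi^{\rm near}+\psi^{\rm far}$, with $\psi^{\rm near}=\vartheta_1p_{t+1}(x,\cdot)$. For $t>N^2$ put $\psi^{\rm near}=0$, and let $\psi^{\rm far}$ be the heat kernel minus its average.

*The far part.* In macroscopic units, every derivative of $\psi^{\rm far}$ in both variables is at most $CN^{-2}\min(t/N^2,e^{-ct/N^2})$. By Theorem 5.3(i) and (5.1), every macroscopic derivative in $x$ of $\int S_t(\psi^{\rm far})\,dt$ has bounded $L^2$ norm. By the Sobolev embedding, this term can be included in $H_N$.

*The near part.* Fix $p\in[2,\log N]$ and put $T=p^{2/a}$. The function $\psi^{\rm near}$ is a combination of functions as in Proposition 5.1, with coefficients of total size $C/t$. Hence
$$\Big\|\int_T^{N^2}S_t(\psi^{\rm near})\,dt\Big\|_p\le C\int_T^\infty t^{-1-a/2}\,dt\le C.$$

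For $t\le T$ the far part is smaller than any power of $N$, so we may use the whole kernel. We have
$$\int_1^TS_t(p_{t+1}(x,\cdot))\,dt=(P_1-P_T)(\mathcal Y_T-\mathcal Y_1)(x)+\int_1^TS_t(p_{t+T}(x,\cdot))\,dt.$$
For $t\in\{1,T\}$, the variable $(P_1-P_T)\mathcal Y_t(x)$ is distributed as a sum of two terms. One is Gaussian with variance $O(\log T)$. The other is a combination of increments $Y_0(y)-Y_0(x)$ with Gaussian weights of width $O(\sqrt T)$. Use Lemma 4.4(b) for $|y-x|\le T$, and the Lipschitz bound beyond this distance. The $L^p$ norm is then at most $C\sqrt{p\log T}$.

In the same way, by (5.1), the last integrand has $L^p$ norm at most
$$CT^{-1}\sqrt{p\log T}+C\sqrt{p/(tT)}.$$
Since $\log T\le C\log p$, the bound on $\xi_N$ follows. Taking $p=\log N$ and a union bound gives (6.1).

*Optimality.* Let $L=\lfloor(\log N)^{1/4}\rfloor$. Choose $cN$ faces $x_i$ inside $N\mathcal K$ at mutual distance at least $\sqrt N$. The Gaussian variables $\Phi_N(x_i+(L,0))-\Phi_N(x_i)$ have variances of order $\log L$ and correlations $o(1)$. By Slepian's lemma, their maximum exceeds $c\sqrt{\log N\log L}$ with probability tending to one. The corresponding increments of $\bar h$ are at most $CL$. ∎

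### 6.3. Extreme values

**Corollary 6.2.** *If $\mathcal K$ has non-empty interior, then with probability tending to one*
$$\max_{N\mathcal K}\bar h-\min_{N\mathcal K}\bar h=\frac{2\sqrt2}\pi\log N+O\big(\sqrt{\log N\log\log N}\big).$$

*Proof.* The covariance of $\Phi_N$ is $\frac1{2\pi}\log\frac N{1+|x-y|}+O(1)$. By [DRZ], the maximum of such a Gaussian field over a box of side $cN$ is $\sqrt{2/\pi}\,\log N+O(\log\log N)$ with probability tending to one. Apply this to $\pm\Phi_N$, on one box inside $N\mathcal K$ and on finitely many boxes covering it, and use (6.1). ∎

## 7. Examples

### 7.1. Rectangular Aztec diamonds

The Law of Large Numbers in [BK] holds for an arbitrary regular sequence of boundary rows. In the liquid region the slope is expressed through a non-real root of an explicit equation, so Definition 2.1 applies. The central limit theorem of [BK] concerns polynomial moments of rows. Theorem 6.1 adds a comparison with the GFF at every face of a compact part of that region.

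### 7.2. Simply connected domains

By [CKP], a limit shape exists when the rescaled domains and their boundary heights converge. Our results then apply to each component of the open set where the limit shape is $C^1$ with non-extremal slope; see [DS] for its regularity. The boundary need not be polygonal, and its microscopic structure is irrelevant.

### 7.3. Holes and other weights

Nothing is assumed about $D_N$ outside $N\mathcal L$. For instance, the number of holes may grow with $N$. Holes and gaseous facets are known to produce discrete Gaussian harmonic components [BGG], [BN], [CD]. So the harmonic function in Theorem 5.3 cannot be omitted, and it need not be Gaussian. The theorem shows that no planar bipartite surroundings can make its gradient large inside $\mathcal L$.

## Appendix A

We prove Lemma 3.1. Put $d=|w-b|$ and $d_0=\rho^{1/3}$. Let $E_1$ be the main term of (3.3), and let $E_2(w,b)=\mathsf C_{\nabla U(b)}(w-b)$. By (2.3) and the definition of $A$, we have $E_1-E_2=O(d^{-2})$ for $d\le2d_0$.

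Taylor's formula gives, for a smooth function $q$,
$$e^{-i\theta}K_U(e^{i\theta}q)=\mathbf v\cdot\nabla q+\tfrac12(\operatorname{div}\mathbf v)\,q+O\big(|\nabla^2q|+\rho^{-1}|\nabla q|+\rho^{-2}|q|\big).$$
Since $A^2\mathbf v$ is divergence free, the main term vanishes when $q$ is $A$ times a holomorphic function of $Z$. Hence $K_UE_1=O(d^{-3})$. Freezing the coefficients gives $K_UE_2=I+O(1/\rho)$.

Glue $E_2$ for $d\le d_0$ to $E_1$ for $d\ge2d_0$ by a smooth cutoff. The resulting kernel $E_0$ satisfies
$$K_UE_0=I+\mathcal D,\qquad|\mathcal D(b',b)|\le C(|b'-b|+d_0)^{-3}.$$
The row and column sums of $|\mathcal D|$ are $O(1/d_0)$. So $E=E_0(I+\mathcal D)^{-1}$ is well defined, and the Neumann series gives
$$|E-E_0|\le\frac C{d_0(d+d_0)}\le Cd^{-4/3}.$$

Next, $K_U\phi_+=O(\rho^{-2})$. Therefore $f=e^U(\phi_+-EK_U\phi_+)$ solves $Kf=0$ and equals $e^U(\phi_++O(1/\rho))$. Exchanging the colors gives $E'$ and $f^*$; the transport equation for the amplitude is the same. ∎

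## Appendix B

Let $\mathfrak F$ be a kernel on the disjoint union of two discs, with coordinates $x$ and $\xi$. Assume that it is holomorphic, except for the singular terms $1/(x-x')$ and $1/(\xi-\xi')$ on the diagonal. For $k$ points in the first disc and $l$ points in the second, put
$$\kappa_{kl}=(-1)^{k+l-1}\sum_{(k+l)\text{-cycles }\pi}\ \prod_i\mathfrak F(z_i,z_{\pi(i)}).$$
For $k+l\ge3$ the poles cancel in pairs, so $\kappa_{kl}$ is holomorphic. The functions $V=\kappa_{11}$ and $c(x,y)=\kappa_{20}(x,y)-(x-y)^{-2}$ are holomorphic as well.

**Lemma B.1.** *When all points in each disc coincide,*
$$\kappa_{21}\kappa_{12}-V(\kappa_{22}+2V^2)=VV_{x\xi}-V_xV_\xi, \tag{B.1}$$
$$\kappa_{40}+6c^2=2c_{xx}-3c_{xy}. \tag{B.2}$$

*Proof.* Conjugating $\mathfrak F$ by a non-vanishing holomorphic function does not change $\kappa_{kl}$. So we may assume that its regular part vanishes on the diagonal. Put $q=\mathfrak F(x,\xi)$ and $r=\mathfrak F(\xi,x)$. Summing over cycles gives
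$$V=-qr,\qquad\kappa_{21}=qr_x-q_xr,\qquad\kappa_{12}=q_\xi r-qr_\xi,$$
$$\kappa_{22}=-2q^2r^2+q_{x\xi}r-q_xr_\xi-q_\xi r_x+qr_{x\xi}.$$
Both sides of (B.1) are then equal to $(qr)^2\,\partial_x\partial_\xi\log(qr)$.

Now apply (B.1) to neighborhoods of two distinct points $x,y$ of the first disc. There $V=(x-y)^{-2}+c(x,y)$. Cancel the terms $-2(x-y)^{-6}-6c\,(x-y)^{-4}$, which appear on both sides. Multiply by $(x-y)^2$ and let $y\to x$. Since $c$ is symmetric, the result is (B.2). ∎
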